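# Homological projective duality for all Pfaffian and symmetric determinantal varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuznetsov conjectured that projectively dual Pfaffian varieties have noncommutative resolutions that are homologically projectively dual. Rennemo and Segal proved this for matrices of odd size. We prove the conjecture in full, which in particular determines the dual of Gr(2,n) for every n. We also prove the corresponding duality for symmetric matrices of every size and rank, as predicted by Hori's duality for orthogonal gauge groups. Both results follow from one acyclicity theorem, proved with a pair of anticommuting Dirac operators.

## 1. Introduction

We work over ℂ. Fix ε = ±1. Let U be the space of n×n matrices with uᵀ = εu, and put N = dim U. Let U′ be a second copy of U, dual to U by the pairing w = Σ uᵢⱼu′ᵢⱼ. Write **P** = ℙ(U) and **P**′ = ℙ(U′). Let Z_k ⊂ **P** and Z′_l ⊂ **P**′ be the loci of rank at most k and at most l.

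For ε = 1 and k even, Z_k has a natural double cover. It parametrizes a quadric together with a family of maximal linear subspaces on it.

### Previous results

Homological projective duality (HPD) was introduced in [K1]. In [K2], Kuznetsov found the duals of Gr(2,6) and Gr(2,7), and he made two conjectures about the case ε = −1:

- For every n, Gr(2,n) is HP dual to a noncommutative resolution of $Z'_{2\lfloor n/2\rfloor-2}$.
- For even k and l with k + l = 2⌊n/2⌋, the varieties Z_k and Z′_l have HP dual noncommutative resolutions.

Here a noncommutative resolution is a coherent sheaf of algebras that has finite homological dimension and is generically a matrix algebra.

Rennemo and Segal [RS] proved the duality for odd n, using the resolutions of Špenko and Van den Bergh [SV]. Their argument uses a Cohen–Macaulay property that fails for even n. The even case has remained open, even for Gr(2,n). There are partial results in [RS, ST, Pi], and Han [Ha] conjectured the block sizes of the Lefschetz decompositions.

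For symmetric matrices, the case k = 1 is due to Kuznetsov [K3]. Rennemo [R] treated Z₂ = Sym²ℙⁿ⁻¹, following work of Hosono and Takagi (see [HT]). A duality in all ranks is predicted by Hori's work [Hor], and it is stated as an expectation in [RS]. For matrices with no symmetry, HPD was proved in [BBF].

### Results

We consider three cases:

- **(a)** ε = −1, k, l ≥ 2 are even, and n = k + l.
- **(b)** ε = −1, k, l ≥ 2 are even, and n = k + l + 1.
- **(c)** ε = 1, k, l ≥ 1, and n = k + l − 1 ≥ 2.

Put X = Z_k and Y = Z′_l, with one modification. In case (c) with kl even, choose one of k, l that is even, and replace the corresponding variety by its double cover. If both are even, either choice is allowed.

In §2 we construct coherent sheaves of algebras 𝒜 on X and ℬ on Y. Both have idempotents e_λ indexed by the same finite set I. We use right modules over 𝒜 and left modules over ℬ.

**Theorem A.** *In each of the cases (a), (b), (c), the following hold.*

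1. *𝒜 and ℬ have finite homological dimension and are generically Azumaya. If l is even, 𝒜 is generically a matrix algebra. If k is even, so is ℬ.*
2. *There are Lefschetz decompositions*
$$D^b(X,\mathcal A)=\langle \mathsf A_0,\mathsf A_1(1),\dots\rangle,\qquad D^b(Y,\mathcal B)=\langle\dots,\mathsf B_1(-1),\mathsf B_0\rangle .$$
*Their blocks $\mathsf A_j=\langle e_\lambda\mathcal A: m_\lambda>j\rangle$ and $\mathsf B_j=\langle \mathcal Be_\lambda: m'_\lambda>j\rangle$ are generated by exceptional collections.*
3. *With these decompositions, (Y,ℬ) is homologically projectively dual to (X,𝒜).*

The integers m_λ are as follows. The list of the m′_λ is obtained by exchanging k and l.

- In case (a), $|I|=\binom{n/2}{k/2}$. We have m_λ = nk/2 for $\binom{n/2-1}{k/2}$ of the indices, and m_λ = n(k−1)/2 for the others. These are the block sizes conjectured in [Ha].
- In cases (b) and (c), m_λ = nk/2 if nk is even. Otherwise the values (nk−1)/2 and (nk+1)/2 occur equally often.

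Case (b) recovers the duality of [RS] by a different proof. Cases (a) and (c) are new, apart from the low-rank and low-dimensional instances already known.

**Theorem B.** *For every n ≥ 4, the Grassmannian Gr(2,n), with the Lefschetz decomposition used in [K2], is HP dual to a noncommutative resolution of $Z'_{2\lfloor n/2\rfloor-2}$.*

The omitted cases k = 0 and l = 0 are the trivial duality between a projective space and the empty set. So Theorems A and B settle both HPD conjectures of [K2].

In §6 we give applications to ordinary smooth varieties: Pfaffian hypersurfaces of every degree, and the Fano fourfold of Ottem and Rennemo.

### Method

The kernel of the duality is Clifford multiplication on the tensor product of two spaces S and Q carrying bilinear forms. It is a form of the kernels in [K2] and [RS].

The main new step is Theorem 3.1. It identifies the Hodge–Dirac operator of a Koszul complex with the sum of two anticommuting Dirac operators. One of these is Parthasarathy's operator for the isometry algebra of S ⊕ Q. This reduces the duality to the fundamental theorems of invariant theory for n vectors in S ⊕ Q. No Cohen–Macaulay property is needed.

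## 2. The algebras and the kernel

Let S = ℂᵏ and Q = ℂˡ carry the standard nondegenerate ε-symmetric forms. Their Gram matrices J and J′ are real orthogonal matrices. Let 𝔤 and 𝔤′ be the Lie algebras of isometries.

The form J⊗J′ on S⊗Q is symmetric. Let Δ be an irreducible ℤ/2-graded module over its Clifford algebra. Thus Δ carries odd operators c_{ab} with
$$c_{ab}c_{a'b'}+c_{a'b'}c_{ab}=2J_{aa'}J'_{bb'}.$$
We integrate the spin action of 𝔤⊕𝔤′ on Δ to a group G×G′ as follows.

- If ε = −1, take G = Sp(S) and G′ = Sp(Q).
- If Y is a double cover, take G = O(S) and G′ = Spin(Q). Here Δ = ⋀(S⊗Q₊), with Q₊ ⊂ Q maximal isotropic. If X is a double cover, exchange the roles of S and Q.
- If k and l are odd, take G = Spin(S)×{±1} and G′ = Spin(Q)×{±1}. The extra elements −1 act by −1 on S and Q respectively, and by the parity operator on Δ.

Here Spin(1) is trivial and Spin(2) is the connected double cover of SO(2). In every case Clifford multiplication is equivariant.

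The *width* wd of a representation is the largest absolute value of a coordinate of one of its weights, in the standard coordinates.

**Lemma 2.1.** *There is a decomposition $\Delta=\bigoplus_{\lambda\in I}S_\lambda\otimes Q_\lambda$. The S_λ are pairwise nonisomorphic irreducible G-modules, and the Q_λ are pairwise nonisomorphic irreducible G′-modules. We have wd S_λ ≤ l/2 and wd Q_λ ≤ k/2. If ε = −1, then for each λ exactly one of these two inequalities is strict.*

*Proof.* Each coordinate of a 𝔤-weight of Δ is a sum of l terms ±1/2, and similarly for 𝔤′. This gives the bounds.

For kl even, the decomposition is skew Howe duality [How]. For ε = −1, it says that I is the set of partitions with at most k/2 rows and at most l/2 columns. The module S_λ has highest weight λ, and the highest weight of Q_λ is the transpose of the complement of λ in this rectangle. Hence wd Q_λ = k/2 exactly when λ₁ < l/2.

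Let k and l be odd. The character of each half of Δ is the character of Δ for Sp(k−1)×Sp(l−1), multiplied by
$$\prod_i(s_i^{1/2}+s_i^{-1/2})\prod_j(q_j^{1/2}+q_j^{-1/2}),$$
where sᵢ and qⱼ are torus coordinates. By Weyl's formula, multiplying by the first product turns the Sp(k−1)-character of highest weight λ into the Spin(k)-character of highest weight λ + (½,…,½). The same holds for the second product. So each half decomposes as claimed. The two halves are distinguished by the factors {±1}. ∎

Each summand has a parity h(λ) ∈ {0,1}. For ε = −1 we normalize the grading of Δ so that h(λ) ≡ |λ| mod 2.

Let x be the generic n×k matrix and y the generic n×l matrix. Their rows are vectors of S and Q. Define
$$A=\Big(\mathbb C[x]\otimes\operatorname{End}\bigoplus_\lambda S_\lambda\Big)^{G},\qquad B=\Big(\mathbb C[y]\otimes\operatorname{End}\bigoplus_\lambda Q_\lambda\Big)^{G'}.$$
For ε = −1 these are the algebras of [SV]. They are graded by polynomial *degree*. In degree zero they are spanned by the projectors e_λ. We write ℂ_λ for the corresponding simple modules.

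Put R = ℂ[U] and R′ = ℂ[U′]. Use the same real orthonormal coordinates u_α and u′_α on U and U′, so that w = Σ u_α u′_α. Let u_α(x) and u′_α(y) be the coordinates of xJxᵀ and yJ′yᵀ. By the first fundamental theorem and the finite generation of covariants, these quadrics make A a finite R-algebra and B a finite R′-algebra.

The group G has a central element acting on S by −1. This element anticommutes with the c_{ab}, so it acts on Δ by a multiple of the parity operator. The same holds for G′. Consequently:

$$e_\kappa Ae_\lambda\text{ and }e_\kappa Be_\lambda\text{ lie in degrees }|h(\kappa)-h(\lambda)|+2\mathbb Z_{\ge0}.\tag{1}$$

Give an element of degree p in either of these spaces the *weight* (p + h(κ) − h(λ))/2. This defines nonnegative gradings on A and B, in which u_α and u′_α have weight one.

Let gr A be the category of finitely generated weight-graded right A-modules, and let gr B be the analogous category of left B-modules. Twists (j) always refer to weight. Put P_λ = e_λA. Every M in gr A is also graded by degree: an element of Me_λ of weight j has degree 2j + h(λ).

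Let 𝒜 and ℬ be the sheaves of algebras defined by the weight gradings. They live on X = Proj ℂ[x]^G and Y = Proj ℂ[y]^{G′}. For this description of the double covers, see [OR, §2].

**Lemma 2.2.** *The sheaf 𝒜 is Azumaya over the locus of rank k. If X is a double cover, it is Azumaya over the locus of rank at least k−1. If l is even, it is the endomorphism algebra of a vector bundle on these loci. The symmetric statements hold for ℬ.*

*Proof.* The image Ḡ of G in GL(S) is Sp(S), O(S) or, for a double cover, SO(S). It acts freely on the set of x for which xJxᵀ has rank k. The group SO(S) also acts freely in rank k−1, since an element fixing a nondegenerate hyperplane pointwise is trivial. So the quotient map is a principal Ḡ-bundle over the cone on the stated locus.

The kernel of G → Ḡ acts on Δ by scalars. Hence End(⊕S_λ) descends to an Azumaya algebra. If l is even, the kernel acts trivially, so ⊕S_λ itself descends. Its covariants are graded by weight in the same way as A, which gives a vector bundle on the projective locus. ∎

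The kernel of the duality is the equivariant operator
$$\tau=\sum_{i,a,b}x_{ia}y_{ib}\,c_{ab}\ \in\ \bigoplus_{\lambda,\kappa}e_\kappa Ae_\lambda\otimes e_\kappa Be_\lambda .$$
The Clifford relations give τ² = w. By (1), τ = τ₀ + τ₁, where τ₀ lowers h by one and has biweight (0,0), while τ₁ raises h by one and has biweight (1,1). Therefore
$$\tau_0^2=\tau_1^2=0,\qquad \tau_0\tau_1+\tau_1\tau_0=w.\tag{2}$$

## 3. The acyclicity theorem

Identify the graded dual of ℂ[y] with ℂ[z], so that y_{ib} acts as ∂/∂z_{ib}. Since J′ is an orthogonal matrix, G′ preserves zJ′zᵀ.

Let Θ be the exterior algebra on generators θ₁,…,θ_N, with contraction operators ι_α. On Hom(Δ,Θ), define $\gamma_{ab}f=-(-1)^{|f|}f\circ c_{ab}$. These operators anticommute with the θ_α and the ι_α, and
$$\gamma_{ab}\gamma_{a'b'}+\gamma_{a'b'}\gamma_{ab}=-2J_{aa'}J'_{bb'}.$$
Put $t_{ab}=\sum_i x_{ia}\,\partial/\partial z_{ib}$. On Ω = ℂ[x,z] ⊗ Hom(Δ,Θ), define
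$$d=\sum_\alpha\big(u_\alpha(x)\,\iota_\alpha+u'_\alpha(\partial_z)\,\theta_\alpha\big)+T,\qquad T=\sum_{a,b}\gamma_{ab}t_{ab}.$$

The first sum squares to Σ u_α(x)u′_α(∂_z). The operator T anticommutes with that sum and has the opposite square. So d² = 0.

Give x and z degree one, and θ_α degree two. Then d is G×G′-equivariant and preserves degree, and Ω is finite-dimensional in each degree.

**Theorem 3.1.** *In positive degrees, the cohomology of (Ω,d) contains no irreducible 𝔤⊕𝔤′-module of 𝔤-width at most l/2 and 𝔤′-width at most k/2.*

*Proof.* **Step 1: a Hermitian form.** Give ℂ[x,z] the positive Hermitian form in which each variable is adjoint to the corresponding derivative.

Diagonalize J⊗J′ by a real orthogonal change of basis. The resulting combinations of the γ_{ab}, together with the operators θ_α ± ι_α, anticommute pairwise and square to ±1. So they generate a finite group. Averaging over this group gives a positive Hermitian form on Hom(Δ,Θ) with
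$$\theta_\alpha^*=\iota_\alpha,\qquad \gamma_{ab}^*=-\sum_{a',b'}J_{aa'}J'_{bb'}\gamma_{a'b'}.$$
By finite-dimensional Hodge theory, ker(d + d*) maps isomorphically onto the cohomology of Ω.

**Step 2: two Dirac operators.** Regrouping terms gives
$$d+d^*=(\delta+\delta^*)+\mathcal D,\qquad \delta=\sum_\alpha\big(u_\alpha(x)+u'_\alpha(z)\big)\iota_\alpha,$$
where
$$\mathcal D=T+T^*=\sum_{a,b}\gamma_{ab}\xi_{ab},\qquad \xi_{ab}=t_{ab}-\sum_{a',b'}J_{a'a}J'_{b'b}\,t_{a'b'}^*,\qquad t^*_{ab}=\sum_i z_{ib}\frac{\partial}{\partial x_{ia}}.$$

Apply t_{ab} to (zJ′zᵀ)ᵢⱼ, and apply the operator subtracted in ξ_{ab} to (xJxᵀ)ᵢⱼ. Both results equal
$$\sum_{b'}\big(x_{ia}J'_{bb'}z_{jb'}+z_{ib'}J'_{b'b}x_{ja}\big).$$
Thus ξ_{ab} annihilates every entry of xJxᵀ + zJ′zᵀ.

Let 𝔢 = (𝔤⊕𝔤′) ⊕ 𝔭 be the isometry Lie algebra of J⊕J′, acting on the rows of the matrix (x z). Here 𝔭 is the off-diagonal part. The calculation shows that the ξ_{ab} form a basis of 𝔭.

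In this basis the trace form has Gram matrix −2J⊗J′. The matrix J⊗J′ is its own inverse, so up to a constant the γ_{ab} satisfy the Clifford relations of the dual basis. Hence 𝒟 is a nonzero multiple of Parthasarathy's Dirac operator for the symmetric pair (𝔢, 𝔤⊕𝔤′). It acts on ℂ[x,z] tensored with a sum of spin modules.

Since ξ_{ab} commutes with u_α(x) + u′_α(z), the operator 𝒟 anticommutes with δ. Being self-adjoint, it also anticommutes with δ*. So (d + d*)² = (δ + δ*)² + 𝒟², and
$$\ker(d+d^*)=\ker\delta\cap\ker\delta^*\cap\ker\mathcal D.\tag{3}$$
All these operators commute with 𝔤⊕𝔤′.

**Step 3: harmonic vectors of small width have invariant coefficients.** Decompose ℂ[x,z] into irreducible 𝔢-modules E_ν, with highest weights ν.

We use the theorem of Huang and Pandžić [HP]. Suppose that the Dirac cohomology ker 𝒟/(ker 𝒟 ∩ im 𝒟) of E_ν contains the 𝔤⊕𝔤′-module of highest weight (σ,σ′). Then (σ + ρ_𝔤, σ′ + ρ_{𝔤′}) is Weyl-conjugate to ν + ρ_𝔢. If k and l are both odd, one appends a zero coordinate to the first vector.

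In our situation 𝒟 is self-adjoint, so its Dirac cohomology is its kernel. Suppose σ and σ′ satisfy the width bounds of the theorem. Then every coordinate of (σ + ρ_𝔤, σ′ + ρ_{𝔤′}) has absolute value at most (k + l − 1 − ε)/2. This number is the first coordinate of ρ_𝔢. Since the Weyl group acts by signed permutations, ν₁ ≤ 0. As k + l ≥ 3, this forces ν = 0.

So a harmonic vector v of such a type lies in ℂ[x,z]^𝔢 ⊗ Hom(Δ,Θ).

**Step 4: invariant theory.** In all three cases n ≤ k + l − ε. In this range, the first and second fundamental theorems say that ℂ[x,z]^𝔢 is the polynomial ring on the N quadrics u_α(x) + u′_α(z). Indeed, for Sp(k+l) the first relation needs k + l + 2 vectors. For SO(k+l), determinants need k + l vectors, and relations among the quadrics need more.

On this subspace δ is therefore the Koszul differential of a polynomial ring, which is exact in positive degrees. If v has positive degree, then v = δv′ for some v′. By (3) we also have δ*v = 0, so v = 0. ∎

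Define
$$\Omega_{\lambda\kappa}=(\Omega\otimes S_\lambda\otimes Q_\kappa)^{G\times G'}=\bigoplus_{\mu\in I}e_\lambda Ae_\mu\otimes(e_\mu Be_\kappa)^*\otimes\Theta .$$
The second equality is Lemma 2.1, and the star denotes the graded dual. In this description,
$$df=\sum_\alpha(u_\alpha\iota_\alpha+u'_\alpha\theta_\alpha)f-(-1)^{|f|}f\circ\tau.\tag{4}$$
The degree-zero part of Ω is Δ*. So Lemma 2.1 and Theorem 3.1 give:

**Corollary 3.2.** *The cohomology of Ω_{λκ} vanishes if λ ≠ κ. If λ = κ, it is ℂ, in degree zero.*

## 4. Lefschetz decompositions

Put a_λ = nk and b_λ = nl, with the following exceptions in case (a):

- a_λ = n(k−1) if wd Q_λ < k/2;
- b_λ = n(l−1) if wd S_λ < l/2.

By Lemma 2.1, in every case a_λ + b_λ = 2N and a_λ, b_λ ≥ n.

**Lemma 4.1.** *The space $\operatorname{Tor}^R_\bullet(e_\kappa Ae_\lambda,\mathbb C)$ lies in degrees at most min(b_λ, b_κ). The space $\operatorname{Tor}^{R'}_\bullet(e_\kappa Be_\lambda,\mathbb C)$ lies in degrees at most min(a_λ, a_κ).*

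*Proof.* By symmetry it suffices to treat A. Howe duality [How] gives $\mathbb C[x]=\bigoplus_\nu M_\nu\otimes S^{[\nu]}$. Here ν runs over certain partitions with at most n parts, and $S^{[\nu]}$ is the corresponding irreducible representation of O(S) or Sp(S).

The R-module M_ν is an irreducible module over 𝔰𝔭₂ₙ if ε = 1, and over 𝔰𝔬₂ₙ if ε = −1. The quadrics u_α(x) span the abelian nilradical of a parabolic subalgebra with Levi factor 𝔤𝔩ₙ. They generate M_ν from the 𝔤𝔩ₙ-module of highest weight ν + (k/2,…,k/2).

So $\operatorname{Tor}^R_\bullet(M_\nu,\mathbb C)$ is the homology of this nilradical. Suppose that it contains the polynomial GLₙ-representation indexed by a partition σ. This representation lies in degree |σ|.

By the Casselman–Osborne theorem [CO], each Levi type in this homology gives the infinitesimal character of M_ν after the shift by ρ. Put c = (k + 1 − ε)/2. The theorem then says that the vectors (σᵢ + c − i) and (νᵢ + c − i), for 1 ≤ i ≤ n, differ by a signed permutation. Hence σ₁ + c − 1 ≤ max(ν₁ + c − 1, n − c). It follows that
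$$|\sigma|\le n\sigma_1\le n\cdot\max(\nu_1,\ n-k+\varepsilon).$$

The module e_κAe_λ is a sum of modules M_ν with ν₁ ≤ max(1, wd S_λ + wd S_κ). The term 1 accounts for the determinant representation of O(S).

In cases (b) and (c), n − k + ε = l, so |σ| ≤ nl. In case (a), n − k + ε = l − 1 and widths are integers. So |σ| ≤ nl always, and |σ| ≤ n(l−1) if either width is less than l/2. ∎

**Proposition 4.2.** *The algebras A and B have finite graded global dimension. Moreover, $\operatorname{Tor}^A_\bullet(\mathbb C_\lambda,\mathbb C_\kappa)$ lies in degrees at most a_λ.*

*Proof.* Give ⊕_λ Ω_{λκ} the homological grading by z-degree plus exterior degree. It is then a complex of projective left A-modules. By Corollary 3.2 it resolves ℂ_κ.

Tensoring with the right module ℂ_λ leaves (e_λBe_κ)* ⊗ Θ, with differential Σ u′_αθ_α. This is the dual of the Koszul complex of e_λBe_κ over R′. So, degree by degree and ignoring homological gradings,
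$$\operatorname{Tor}^A_\bullet(\mathbb C_\lambda,\mathbb C_\kappa)\cong\operatorname{Tor}^{R'}_\bullet(e_\lambda Be_\kappa,\mathbb C)^*.$$

The right side is finite-dimensional by the syzygy theorem, and Lemma 4.1 bounds its degrees. The degree-zero part of A is semisimple, so finite-dimensionality bounds the length of every minimal graded resolution, on either side. The argument for B is symmetric. ∎

After localization, Proposition 4.2 and Lemma 2.2 prove Theorem A(1).

**Proof of Theorem A(2).** Put
$$m_\lambda=\lfloor(a_\lambda+h(\lambda))/2\rfloor,\qquad m'_\lambda=\lfloor(b_\lambda+h(\lambda))/2\rfloor.$$
These integers lie between 1 and N−1. Write 𝒫_λ = e_λ𝒜 and p(λ,j) = 2j − h(λ). Then
$$j\ge0\iff p(\lambda,j)\ge-1,\qquad j<m_\lambda\iff p(\lambda,j)\le a_\lambda-2.$$

*Semiorthogonality.* The local cohomology of R at the origin lies in degrees at most −2N. By Lemma 4.1, the local cohomology of e_κAe_λ lies in degrees at most b_λ − 2N = −a_λ.

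Let 0 ≤ j < m_λ and j′ ≥ 0. In e_κAe_λ, weight j′ − j corresponds to degree p(κ,j′) − p(λ,j), which exceeds −a_λ. Therefore
$$\operatorname{RHom}(\mathcal P_\lambda(j),\mathcal P_\kappa(j'))=\text{the weight }j'-j\text{ part of }e_\kappa Ae_\lambda .$$
This vanishes for j′ < j. For j′ = j it is ℂ when λ = κ, and otherwise it vanishes unless h(λ) > h(κ). So the objects 𝒫_λ(j), for 0 ≤ j < m_λ, form a strong exceptional collection of the required shape.

Taking j = 0 also gives
$$A=\bigoplus_{i\ge0}\mathrm R\Gamma(\mathbf P,\mathcal A(i)).\tag{5}$$

*Generation.* Let j ≥ m_λ, and sheafify the minimal resolution of the simple quotient of P_λ(j). By Proposition 4.2, this gives a finite resolution of 𝒫_λ(j) by sums of objects 𝒫_κ(j′) with
$$-1\le p(\lambda,j)-a_\lambda\le p(\kappa,j')<p(\lambda,j).$$
By induction on p, the collection generates every 𝒫_λ(j) with j ≥ 0. The Koszul complex of **P** then gives all twists. These generate Dᵇ(X,𝒜) by Proposition 4.2.

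The same argument applies to right ℬ-modules. Dualizing into ℬ gives the stated decomposition for left modules. ∎

## 5. The duality

Until the last subsection, we use only that h is an integer-valued function which lifts the parity and satisfies (1) and (5). We will need this freedom in §6.

### The affine duality

Put Ã = A⊗R′ and C = Ã/(w). Both are bigraded, by the weight in A (the first weight) and the weight in R′ (the second weight).

The element w is a nonzerodivisor in Ã. So C is quasi-isomorphic to the Koszul dg algebra Ã[η], where η² = 0 and dη = w. We identify their derived categories.

Let 𝒲 ⊂ Dᵇ(gr C) consist of the objects whose restriction to Ã lies in the thick subcategory generated by the modules P_λ⊗R′(j), for λ ∈ I and j ∈ ℤ. For F ∈ Dᵇ(gr B), define
$$\Phi(F)=\bigoplus_\lambda P_\lambda\otimes e_\lambda F\,[h(\lambda)].$$
We add τ₀ to the differential and let η act by τ₁. By (2), this defines an R′-linear functor Φ: Dᵇ(gr B) → 𝒲.

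Define also
$$\Psi_\kappa:\mathcal W\to D^b(\operatorname{gr}R'),\qquad \Psi_\kappa(M)=M\otimes_A^{\mathrm L}\mathbb C_\kappa\,[-h(\kappa)].$$
The entries of τ₀ have positive degree in A, so Ψ_κΦ(F) = e_κF. By the graded Nakayama lemma, M = 0 if all the Ψ_κ(M) vanish.

**Lemma 5.1.** *For M ∈ 𝒲, the map*
$$\operatorname{ev}:\operatorname{Hom}(\Phi(Be_\kappa),M[i])\to H^i(\Psi_\kappa M)_0,\qquad f\mapsto\Psi_\kappa(f)(e_\kappa),$$
*is bijective. Here the subscript denotes the part of weight zero.*

*Proof.* First take M = P_λ⊗ℂ(j), where ℂ is the residue field of R′.

Recall how to compute morphisms between bounded dg modules M₁, M₂ over Ã[η]. The diagonal bimodule has the standard periodic resolution, with maps η⊗1 − 1⊗η. Suppose there are no higher Ext groups over Ã from the terms of M₁ to twists of the terms of M₂. The resolution then gives
$$\operatorname{RHom}(M_1,M_2)=\bigoplus_{t\ge0}\operatorname{Hom}_{\tilde A}(M_1,M_2(t,t))[-2t].\tag{6}$$
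The differential is the supercommutator with d + η.

The complex (R′)*⊗Θ, with differential Σ u′_αθ_α, is a graded injective resolution of ℂ. Let M₂ = P_λ⊗(R′)*⊗Θ, with η acting by Σ u_αι_α. This dg module is quasi-isomorphic to P_λ⊗ℂ.

Take M₁ = Φ(Be_κ) = ⊕_μ P_μ⊗e_μBe_κ[h(μ)]. The Ext condition holds because P_μ is projective and (R′)* is injective.

Now sum (6) over all twists M₂(0,j). The sum over t supplies all weights of e_λAe_μ, and the sum over j supplies all weights of (e_μBe_κ)*⊗Θ. The resulting complex is Ω_{λκ}, with the differential (4).

By Corollary 3.2, the source of ev, summed over i and j, is one-dimensional if λ = κ and zero otherwise. The same is true of the target. For λ = κ, applying Φ to the projection Be_κ → ℂ_κ gives a morphism with nonzero image under ev. So ev is bijective for M = P_λ⊗ℂ(j). It is therefore bijective on the thick subcategory generated by these objects.

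Represent a general M ∈ 𝒲 by a bounded complex in gr C. Let $M_{\ge p}$ be the subcomplex of second weight at least p. Each quotient $M_{\ge j}/M_{\ge j+1}$ is a complex of A-modules, and it lies in ⟨P_λ⟩ by the definition of 𝒲. Hence ev is bijective for $M/M_{\ge p}$.

For fixed i and large p, both sides of ev vanish on $M_{\ge p}$. For the target this is clear. For the source, resolve Φ(Be_κ) by finitely generated projective C-modules. Only finitely many terms contribute, and their generators have bounded second weight. The long exact sequences now give the claim for M. ∎

**Theorem 5.2.** *The functor Φ: Dᵇ(gr B) → 𝒲 is an equivalence.*

*Proof.* For M = Φ(F), the composite ev∘Φ is the usual isomorphism Hom(Be_κ, F[i]) = Hⁱ(e_κF)₀. The modules Be_κ(j) generate Dᵇ(gr B) by Proposition 4.2. So Lemma 5.1 shows that Φ is fully faithful.

For M ∈ 𝒲, consider the graded B-module
$$\mathbb H(M)=\bigoplus_{i,j}\operatorname{Hom}(\Phi(B),M(0,j)[i]).$$
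By Lemma 5.1 it is finitely generated over R′, and it vanishes only if M = 0. We show that M lies in the image of Φ by induction on the projective dimension of ℍ(M), which is finite.

Choose a finite sum F of shifts of modules Be_κ(j), and a morphism Φ(F) → M that is surjective on ℍ. If ℍ(M) is projective, we can choose it to be bijective on ℍ, and it is then an isomorphism. Otherwise ℍ of its cone has smaller projective dimension. So the cone lies in the image of Φ, and hence so does M. ∎

### The projective duality

Let **H** ⊂ **P**×**P**′ be the incidence divisor, with projection π: **H** → **P**. We write Dᵇ(**H**,𝒜) for the derived category of coherent π*𝒜-modules. This is the universal hyperplane section of (X,𝒜).

Put $\mathsf A_0=\langle\mathcal P_\lambda:\lambda\in I\rangle$. Let 𝒞 ⊂ Dᵇ(**H**,𝒜) consist of the objects whose pushforward to **P**×**P**′ lies in $\mathsf A_0\boxtimes D^b(\mathbf P')$.

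Suppose $\mathsf A_0$ is the first block of a Lefschetz decomposition. Then, by adjunction, 𝒞 is the right orthogonal to the categories $\mathsf A_j(j)\boxtimes D^b(\mathbf P')$ for j ≥ 1. So 𝒞 is by definition the HP dual category [K1, Pe].

Sheafifying Φ gives a **P**′-linear functor
$$\bar\Phi:D^b(Y,\mathcal B)\to\mathcal C,\qquad \bar\Phi(\mathcal F)=\bigoplus_\lambda\mathcal P_\lambda\boxtimes e_\lambda\mathcal F\,[h(\lambda)].$$
It is a kernel functor. Its kernel is the sheafification of the bimodule Φ(B), which lives on the incidence divisor in X×Y.

**Theorem 5.3.** *The functor $\bar\Phi$ is an equivalence. It takes ⟨ℬe_λ : λ ∈ I⟩ to the category generated by the left-adjoint projection of $\pi^*\mathsf A_0$ to 𝒞.*

*Proof.* Following Orlov [O], consider the truncated derived section functors
$$\Gamma(\mathcal M)=\bigoplus_{i,j\ge0}\mathrm R\Gamma(\mathbf H,\mathcal M(i,j)),\qquad \Gamma'(\mathcal F)=\bigoplus_{j\ge0}\mathrm R\Gamma(\mathbf P',\mathcal F(j)).$$
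They are right adjoint to sheafification on complexes in nonnegative weights. Sheafifying their values recovers ℳ and ℱ. By (5) and the Künneth formula,
$$\Gamma(\mathcal P_\lambda\boxtimes\mathcal G)=P_\lambda\otimes\Gamma'(\mathcal G)\qquad\text{for }\mathcal G\in D^b(\mathbf P'),\tag{7}$$
where the left side is computed on **P**×**P**′.

If ℳ ∈ 𝒞, then (7) shows that Γ(ℳ) ∈ 𝒲. By Theorem 5.2, Γ(ℳ) ≅ Φ(F) for some F. Sheafifying, we see that $\bar\Phi$ is essentially surjective.

Next let F = Γ′(ℱ). Over Ã, the complex Φ(F) has a finite filtration whose quotients are sums of shifts of the P_λ⊗e_λF. So (7) shows that the unit $\Phi(F)\to\Gamma(\bar\Phi\mathcal F)$ is an isomorphism. With Fᵢ = Γ′(ℱᵢ), we obtain
$$\operatorname{Hom}(\bar\Phi\mathcal F_1,\bar\Phi\mathcal F_2)=\operatorname{Hom}(\Phi F_1,\Phi F_2)=\operatorname{Hom}(F_1,F_2)=\operatorname{Hom}(\mathcal F_1,\mathcal F_2).$$
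Thus $\bar\Phi$ is an equivalence.

By (1) and (5), the 𝒫_λ form an exceptional collection, and $\mathsf A_0$ is identified with ⟨P_λ⟩ ⊂ Dᵇ(gr A). On this category, the functor $-\otimes^{\mathrm L}_A\mathbb C_\kappa$ is corepresented by an object $\mathcal P_\kappa^\vee$ of the dual exceptional collection. These objects generate $\mathsf A_0$.

Under this identification, $\pi_*\bar\Phi\mathcal F$ is the part of Φ(F) of second weight zero. Hence, naturally in ℱ,
$$\operatorname{RHom}(\pi^*\mathcal P_\kappa^\vee,\bar\Phi\mathcal F)=(e_\kappa F)_0[h(\kappa)]=\operatorname{RHom}(\mathcal Be_\kappa,\mathcal F)[h(\kappa)].$$
By Yoneda's lemma, the projection of $\pi^*\mathcal P_\kappa^\vee$ to 𝒞 is a shift of $\bar\Phi(\mathcal Be_\kappa)$. ∎

### Proof of Theorem A(3)

The first assertion of Theorem 5.3 identifies Dᵇ(Y,ℬ) with the HP dual of Dᵇ(X,𝒜).

The decomposition of Dᵇ(X,𝒜) has length less than N, and its blocks are generated by exceptional collections. So the main theorem of HPD applies, in the noncommutative form of [Pe, Theorem 8.7]. It gives 𝒞 a dual Lefschetz decomposition whose largest block is the projection of $\pi^*\mathsf A_0$.

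By Theorem 5.3 this block is $\mathsf B_0$. A dual Lefschetz decomposition is determined by its largest block, so this decomposition is the one in Theorem A(2). ∎

## 6. Grassmannians and linear sections

**Proof of Theorem B.** Take ε = −1 and k = 2. Then I = {0,…,l/2}, where l/2 = ⌊n/2⌋ − 1, and Sᵢ = SymⁱS. Replace the parity function by h(i) = i.

Tensoring with the standard representation of a symplectic group changes the size of a partition by one. So (1) still holds for both A and B.

By §4, the local cohomology of A lies in degrees at most −n. It therefore lies in weights at most (−n + l/2)/2 < 0. So (5) still holds, and Theorem 5.3 applies.

Let 𝒰 be the tautological bundle on Gr(2,n). Morphisms Symⁱ𝒰 → Sym^{i′}𝒰(j) are the SL₂-equivariant polynomial maps of degree i − i′ + 2j. Thus 𝒜 = ℰnd(⊕ Symⁱ𝒰). Consequently Dᵇ(X,𝒜) = Dᵇ(Gr(2,n)), and
$$\mathsf A_0=\langle \operatorname{Sym}^{\lfloor n/2\rfloor-1}\mathcal U,\dots,\mathcal U,\mathcal O\rangle .$$
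This is the first block of the Lefschetz decomposition constructed in [K4] and used in [K2].

By Theorem 5.3, the HP dual is (Y,ℬ). This is a noncommutative resolution by Lemma 2.2 and Proposition 4.2, whose proofs do not depend on the choice of h. ∎

We return to the parity function h. Let L ⊂ U′ be a subspace of dimension r. Let X_L and Y_L be the derived restrictions of X to ℙ(L^⊥) and of Y to ℙ(L). For general L these are the ordinary linear sections. Theorem A and [Pe, Theorem 8.7] give the following.

**Corollary 6.1.** *There is a category 𝒞_L with semiorthogonal decompositions*
$$\operatorname{Perf}(X_L,\mathcal A)=\langle\mathcal C_L,\mathsf A_r(1),\mathsf A_{r+1}(2),\dots\rangle,$$
$$\operatorname{Perf}(Y_L,\mathcal B)=\langle\dots,\mathsf B_{N-r+1}(-2),\mathsf B_{N-r}(-1),\mathcal C_L\rangle .$$
*In particular, in case (c) with r = nk/2, the categories Perf(X_L,𝒜) and Perf(Y_L,ℬ) are equivalent.*

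We give two consequences that involve only ordinary smooth varieties.

**Corollary 6.2 (Pfaffian hypersurfaces).** *Let d ≥ 3 and 2 ≤ r ≤ 6. Let Y_L ⊂ ℙʳ⁻¹ be a general Pfaffian hypersurface of degree d, and let X_L ⊂ Gr(2,2d) be the dual linear section of codimension r. Then Dᵇ(X_L) and Dᵇ(Y_L) have a common semiorthogonal component. Its complements are generated by exceptional collections of vector bundles, of respective lengths*
$$(d-1)(2d-r)+\max(d-r,0)\qquad\text{and}\qquad\max(r-d,0).$$

*Proof.* Use case (a) with k = 2. The locus of rank at most 2d − 4 has codimension 6, so ℙ(L) avoids it. By Lemma 2.2, both algebras are then Morita trivial on the sections. One of the m_λ equals d, the other d − 1 equal 2d, and m′_λ = N − m_λ. Now apply Corollary 6.1. ∎

For (d,r) = (3,6) this is Kuznetsov's theorem on Pfaffian cubic fourfolds. For r ≤ d, Segal and Thomas [ST] constructed an embedding of Dᵇ(Y_L) in Dᵇ(X_L). The corollary gives a full decomposition. For example, the derived category of their Fano elevenfold is generated by that of a quintic threefold and twenty exceptional bundles.

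Ottem and Rennemo [OR] constructed the first Fano varieties with torsion in H³. Their fourfold is the preimage Y_L of a general ℙ⁵ in the double cover of the symmetric determinantal quintic in ℙ¹⁴. The dual section X_L ⊂ Sym²ℙ⁴ is a smooth surface of degree 35. The following decomposition is predicted in [OR].

**Corollary 6.3.** *There are exceptional vector bundles E₁,…,E₄ on the Ottem–Rennemo fourfold such that*
$$D^b(Y_L)=\langle E_1,E_2,E_3,E_4,\ D^b(X_L)\rangle .$$

*Proof.* Use case (c) with (k,l,n) = (2,4,5), with Y the double cover, and r = 6. The S_λ are the four irreducible O(2)-modules of width at most 2. We have N = 15, m_λ = 5 and m′_λ = 10.

The locus Z₁ has dimension 4 and the locus Z′₂ has dimension 8. So they are avoided by ℙ(L^⊥) = ℙ⁸ and ℙ(L) = ℙ⁵ respectively. By Lemma 2.2, both algebras are Morita trivial on the sections.

Corollary 6.1 now gives 𝒞_L = Dᵇ(X_L). Its complement in Dᵇ(Y_L) is $\mathsf B_9(-1)$, which is generated by four exceptional bundles. ∎
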